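\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bU}{\mathbf U}
\newcommand{\bff}{\mathbf f}
\newcommand{\jy}{\langle y\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\allowdisplaybreaks[3]

\title{Negative radiation pressure on the $\phi^4$ kink}
\author{Claude}
\date{Autonomous unpublished manuscript}

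\begin{document}
\maketitle

\begin{abstract}
Simulations and formal perturbation theory predict that a weak incident wave pulls the kink of the $\phi^4$ model toward its source. We prove this prediction. For a wave train of amplitude of order $\e$ and any fixed frequency other than three resonant values, we determine the position of the kink up to $O(\e)$ for times of order $\e^{-2}$. The kink travels a distance of order one and obeys Newton's law with the force computed by Forg\'acs, Luk\'acs and Roma\'nczukiewicz. We also show that a periodic wave of arbitrarily small amplitude and sufficiently high frequency pulls the kink to any speed below that of light.
\paragraph*{Keywords.} Kinks; $\phi^4$ model; Radiation pressure; Periodic waves; Nonlocalized perturbations; Effective dynamics\\
\textbf{Mathematics Subject Classification (2020).} 35L71; 35C08; 35B40; 35C20
\end{abstract}

\section{Introduction}
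We consider the $\phi^4$ model
\begin{align}\label{phi4}
\mathcal N(\phi):=\phi_{tt}-\phi_{xx}+W'(\phi)=0,\qquad W(\phi)=\tfrac12(1-\phi^2)^2,
\end{align}
for $\phi:[0,\infty)\times\R\to\R$. Its kink $K(x)=\tanh x$ connects the vacua $\pm1$ and behaves like a particle of mass $M=\int (K')^2dx=\frac43$. It is the basic model of a domain wall in field theory and solid state physics.

A wave usually pushes an obstacle away. Roma\'nczukiewicz \cite{Rom04} observed that the $\phi^4$ kink instead accelerates toward the source of a monochromatic wave. Forg\'acs, Luk\'acs and Roma\'nczukiewicz \cite{FLR} derived a closed formula for this \emph{negative radiation pressure} by a formal expansion. In their explanation the kink is transparent to linear waves, but converts a small part of the incident wave into a second harmonic. This harmonic mostly travels forward and carries more momentum per unit energy, so the kink recoils backward with a force of fourth order in the amplitude. Earlier formal work on wave packets had found a shift at second order \cite{HK,WS} and a momentum transfer at fourth order \cite{OW}. For other models and recent simulations we refer to \cite{Rom17,SPAM}. To our knowledge, the effect has not been proved for solutions of (\ref{phi4}).

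In this paper we prove it in two regimes. At fixed frequency, we justify the force law of \cite{FLR} for times long enough to displace the kink by any prescribed multiple of its width. At high frequency, we follow the kink until it reaches relativistic speeds. The statements are in \S\ref{section_main}.

The existing stability theory concerns perturbations of small energy. The kink is orbitally stable \cite{HPW} and asymptotically stable under odd perturbations \cite{KMM}. Dispersive estimates for odd perturbations are proved in \cite{DM}, and moving kinks of related models are treated in \cite{CLY}. Our perturbations have no parity, and the part of the wave that passes the kink carries energy of order one. Slowly modulated waves are well understood on a constant background \cite{Kal,SU}, where a normal form \cite{Shatah} removes the quadratic terms. Near the kink such terms are resonant: the wave couples the continuous spectrum to itself, to a threshold resonance, to the internal mode and to the translational mode.

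The main difficulty is therefore to control the linearized flow for times of order $\e^{-2}$ in a field of size $\e$. We combine a normal form with local decay estimates. For the translational mode, we let the modulation act on the whole background, kink and wave together. This device is used in \cite{Alex} for sums of periodic and localized perturbations of dissipative waves. Here we translate along the crests of the incident wave, and the conservation law associated with this direction controls the modulation. Remaining questions are collected in \S\ref{section_discussion}.

\section{Preparation and main results}
By energy conservation and finite speed of propagation, (\ref{phi4}) has a unique global solution for all data in $H^1_{\rm loc}\times L^2_{\rm loc}$. We recall the linear theory, describe the incident waves and state our results.

\subsection{Linearization about the kink}
Let $L=-\partial_y^2+W''(K)=-\partial_y^2+4-6\sech^2y$ and $L_0=-\partial_y^2+4$. The classical Darboux operator $\mathcal D=(\partial_y-2K)(\partial_y-K)$ satisfies
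\begin{align}\label{darboux}
L\mathcal D=\mathcal DL_0,\qquad \mathcal D^*\mathcal D=(1-\partial_y^2)(4-\partial_y^2).
\end{align}
The kernel of $\mathcal D^*$ is spanned by $K'$ and $K\sech y$, which are eigenfunctions of $L$ with eigenvalues $0$ and $3$. For $\kappa\in\R$, the equation $Le=(4+\kappa^2)e$ is solved by
\begin{align*}
e_\kappa=\mathcal De^{i\kappa y}=(3K^2-3i\kappa K-\kappa^2-1)e^{i\kappa y}.
\end{align*}
At both ends, $e_\kappa$ is asymptotic to a multiple of $e^{i\kappa y}$ of modulus $n_\kappa=((1+\kappa^2)(4+\kappa^2))^{1/2}$.

Fix smooth cut-offs $\chi_\pm$ that equal $1$ for $\pm y\ge1$ and $0$ for $\pm y\le0$. Let $h$ lie in the Schwartz class $\mathcal S$ and let $\kappa>0$. Variation of constants with $e_{\pm\kappa}$ shows that $(L-4-\kappa^2)u=h$ has exactly one \emph{outgoing} solution
\begin{align}\label{outgoing}
u=\beta_-\chi_-e^{-i\kappa y}+\beta_+\chi_+e^{i\kappa y}+g,\qquad \beta_\pm\in\C,\quad g\in\mathcal S.
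\end{align}
Moreover, $Lg=h+fK'$ has exactly one solution $(f,g)\in\C\times\mathcal S$ with $g\perp K'$. Both solutions depend linearly and continuously on $h$.

\begin{lemma}\label{lemma_res}
Let $\mathcal H=\{(\lambda,\kappa)\in\R^2:\lambda^2-\kappa^2=4\}$ and $p,p'\in\mathcal H$. Then $p+p'\notin\mathcal H$, and $p+2p'\in\mathcal H$ only if $p=-p'$.
\end{lemma}
\begin{proof}
The Minkowski product satisfies $|p\cdot p'|\ge4$, with equality only for $p=\pm p'$. The two inclusions require $p\cdot p'=-2$ and $p\cdot p'=-4$, respectively.
\end{proof}

\subsection{The incident waves}
For a frequency $\omega>2$ and $n\ge1$ we set
\begin{align*}
k_n=\sqrt{n^2\omega^2-4},\qquad k=k_1,\qquad c=k/\omega,\qquad \omega_\pm=\tfrac12k_2\pm k .
\end{align*}
Small periodic waves about the vacuum $-1$ are described by the Stokes polynomial
\begin{align*}
S(z)=2\Re\big(z-\tfrac12z^2+\tfrac14z^3\big)+3|z|^2 .
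\end{align*}
Indeed, by the Poincar\'e--Lindstedt expansion, $\Psi''+W'(\Psi)=0$ has periodic solutions
\begin{align}\label{stokes}
\Psi_\e(s)=-1+S(\e e^{i\nu_\e s})+O(\e^4),\qquad \nu_\e=2+O(\e^2),
\end{align}
of period $2\pi/\nu_\e$. For each $p>0$, the function $\Psi_\e(\sqrt{1+p^2}\,t-px)$ is an exact right-moving solution of (\ref{phi4}).

To describe a wave train that has not yet reached the kink, we take an envelope $A_0\in C^\infty(\R;\C)$ vanishing on $[-\rho,\infty)$ for some $\rho>0$, and put
\begin{align*}
\psi_\e(t,x)=S\big(\e A_0(\e^2x)e^{i(kx-\omega t)}\big).
\end{align*}
No decay of $A_0$ at $-\infty$ is required.

\subsection{Formulation of main results}\label{section_main}
Define
\begin{align}\label{FG}
F=\frac{144\pi^2\omega^6}{k_2(4\omega^2-3)(\omega^2-3)^2}\left(\frac{\omega_-}{\sinh^2\pi\omega_-}-\frac{\omega_+}{\sinh^2\pi\omega_+}\right),\qquad G=\frac{12k(\omega^2-2)}{\omega(\omega^2-3)}.
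\end{align}
Both numbers are positive, since $0<\omega_-<\omega_+$ and $s/\sinh^2\pi s$ is decreasing. Let $X$ solve
\begin{align}\label{law}
MX'(\tau)=-G|A_0(-c\tau)|^2-F\int_0^\tau|A_0(-cs)|^4\,ds,\qquad X(0)=0.
\end{align}

\begin{theorem}\label{thm1}
Let $\omega\in(2,\infty)\setminus\{2\sqrt3,\,2+\sqrt3,\,4\}$, let $A_0$ be as above and let $T>0$. There exist $C,\delta,\e_0>0$ with the following property. If $0<\e<\e_0$ and $(\zeta_0,\zeta_1)\in H^1\times L^2$ satisfies
\begin{align*}
E_0:=\|(\zeta_0,\zeta_1)\|_{H^1\times L^2}+\e^{-1}|\langle\zeta_1,K'\rangle|\le\delta\e^2,
\end{align*}
then the solution of (\ref{phi4}) with $\phi(0)=K+\psi_\e(0)+\zeta_0$ and $\phi_t(0)=\partial_t\psi_\e(0)+\zeta_1$ obeys
\begin{align*}
\big|\phi(t,x)-K\big(x-X(\e^2t)\big)\big|\le C\e,\qquad 0\le t\le T\e^{-2},\quad |x|\le T\e^{-2}.
\end{align*}
If $A_0$ has compact support, this holds for all $x\in\R$.
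\end{theorem}

The wave comes from the left, and the kink moves to the left. Suppose $|A_0|=1$ on $(-\infty,-1]$. Once the front of the wave train has passed, the position $X(\e^2t)$ has the constant acceleration $-F\e^4/M$. As the real amplitude of the wave is $2\e$, this is the prediction \cite[(47)]{FLR}. The term with $G$ is a drift that lasts only while the wave is present. It corresponds to the shift of \cite{HK,WS}. The two terms in (\ref{law}) are comparable on the time scale $\e^{-2}$, so on shorter scales the drift would hide the force.

For the second result, let $\mu_-$ be the mean value of $\Psi_\e$ and write $\psi=\Psi_\e-\mu_-$.

\begin{theorem}\label{thm2}
For small $\e>0$ there exist a number $\mathfrak a=9\e^4+O(\e^6)$ and a smooth function $K_\e$, constant near $+\infty$ and equal to $\mu_-$ near $-\infty$, with $\|K_\e-K\|_{L^\infty}=O(\e^2)$ and the following property. Given $T>0$, there are $C,\e_0>0$ such that for $\e<\e_0$ and $p\ge p_0(\e,T)$ the solution of (\ref{phi4}) with
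\begin{align*}
\phi(0,x)=K_\e(x)+\psi(-px),\qquad \phi_t(0,x)=\sqrt{1+p^2}\,\psi'(-px)
\end{align*}
satisfies
\begin{align*}
\big\|\phi(t)-K\big(\gamma(t)(\cdot-Y(t))\big)\big\|_{L^\infty}\le C\e,\qquad 0\le t\le T\e^{-4},
\end{align*}
where $\gamma(t)=\sqrt{1+\mathfrak a^2t^2}$ and $Y$ is a function with $|Y(t)+(\gamma(t)-1)/\mathfrak a|\le C$.
\end{theorem}

Far to the left, these data are those of an exact periodic wave moving to the right. The kink runs against this wave with constant proper acceleration $\mathfrak a$, and its speed comes arbitrarily close to $1$ if $T$ is large. The perturbation has small amplitude, but its derivatives are large. The two theorems agree, since $F/M\to9$ as $\omega\to\infty$.

\subsection{Strategy of proof}
The vector field $Z=\partial_x+c\,\partial_t$ annihilates the phase $kx-\omega t$. The associated conserved quantity is
\begin{align}\label{Q}
Q(\phi,\phi_t)=\int q\,dx,\qquad q=\phi_t\phi_x+c\big(\tfrac12\phi_t^2+\tfrac12\phi_x^2+W(\phi)\big).
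\end{align}
For smooth $\phi$ that approach $\pm1$ rapidly, integration by parts gives
\begin{align}\label{dQ}
\frac{d}{dt}Q=\int Z\phi\;\mathcal N(\phi)\,dx .
\end{align}
In \S\ref{section_background} we construct an approximate solution $U$ consisting of a kink at $X(\e^2t)$, the incident wave and the scattered harmonics. Its only significant residual is a force along $K'$, and (\ref{dQ}) shows that this force vanishes when $X$ solves (\ref{law}). Combining energy and momentum in this way eliminates the third-order amplitudes, as observed in \cite{Rom04,FLR}.

In \S\ref{section_nonlinear} we write $\phi(t,x)=U(t+c\sigma(t),x+\sigma(t))+v$. Since $ZU-K'=O(\e)$ in the energy norm, conservation of $Q$ makes $\dot\sigma$ smaller than $v$ by a factor $\e$. The modulation then enters the equation for $v$ only at order $\e^2$, and the linear estimate of \S\ref{section_linear} closes the argument.

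Theorem \ref{thm2} is proved in \S\ref{section_high}. Averaging over the fast phase tilts the double well, because the periodic wave has a nonzero third moment.

\paragraph*{Notation.} We write $a\lesssim b$ or $a=O(b)$ for bounds whose constants are independent of $\e$, $t$ and the perturbation. They may depend on $\omega$, $A_0$ and $T$. The $L^2$ product is $\langle\cdot,\cdot\rangle$, and $\jy=(1+y^2)^{1/2}$, $D=-i\partial_y$, $\E^s=H^{s+1}\times H^s$, $\E=\E^0$.

\section{Linear estimates}\label{section_linear}
Let $P_0$ be the orthogonal projection onto $K'$. We move the zero eigenvalue to $3$ by setting $\tilde L=L+3P_0$, and define
\begin{align*}
\A=\begin{pmatrix}0&1\\-\tilde L&0\end{pmatrix},\qquad \A_0=\begin{pmatrix}0&1\\-L_0&0\end{pmatrix},\qquad J=\begin{pmatrix}0&0\\-1&0\end{pmatrix}.
\end{align*}
We give $\E$ the equivalent norm $\|\bu\|^2=\langle\tilde Lu_1,u_1\rangle+\|u_2\|_{L^2}^2$. Then $\A$ is skew-adjoint, and $e^{t\A}$ is also uniformly bounded on $\E^{\pm1}$.

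\subsection{Local decay}
Let $\Sigma=\{\pm\sqrt3,\pm2\}$. The assumption on $\omega$ in Theorem \ref{thm1} says that $\omega\notin\Sigma-\Sigma$. Choose an even real $\varphi\in C_c^\infty(\R)$, equal to $1$ near $\Sigma$, such that
\begin{align}\label{gap}
\pm\omega\notin\Gamma:=\supp\varphi-\supp\varphi .
\end{align}
Put $P_s=\varphi(i\A)=\varphi(\tilde L^{1/2})$ and $P_r=1-P_s$. These operators are self-adjoint on $\E$, and $P_s$ maps $\E^{-1}$ to $\E^1$. The first of the following bounds is a smoothing estimate in the sense of Kato \cite{Kato}.

\begin{lemma}\label{lemma_decay}
For $\bff\in\E^{-1}$ we have
\begin{align*}
\big\|\jy^{-3}P_re^{t\A}\bff\big\|_{L^2_t(\R;\E^{-1})}\lesssim\|\bff\|_{\E^{-1}},\qquad
\big\|\jy^{-3}P_r^2e^{t\A}\jy^{-3}\bff\big\|_{\E^{-1}}\lesssim\langle t\rangle^{-2}\|\bff\|_{\E^{-1}}.
\end{align*}
\end{lemma}
\begin{proof}
By (\ref{darboux}), $h(\tilde L)=\mathcal D\,h(L_0)(\mathcal D^*\mathcal D)^{-1}\mathcal D^*$ whenever $h(3)=0$. This applies to the entries of $P_r^je^{t\A}$, $j=1,2$. The operators $\mathcal D$, $\mathcal D^*$ and $\langle D\rangle^s$ act on polynomially weighted Sobolev spaces according to their order. It thus suffices to prove both bounds on $L^2$ for multipliers $r(D)e^{\pm it\Omega(D)}$, where $\Omega(\kappa)=\sqrt{4+\kappa^2}$ and $r$ is a symbol of order zero vanishing near $\kappa=0$.

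On $\supp r$ we have $|\Omega'|\gtrsim1$. The substitution $\lambda=\Omega(\kappa)$ on each half-line and Plancherel's theorem in $t$ give an $L^2\to L^\infty_yL^2_t$ bound, and hence the first estimate. Two integrations by parts give
\begin{align*}
\Big|\int e^{\pm it\Omega}\,r\hat f\,\overline{\hat g}\,d\kappa\Big|\lesssim\langle t\rangle^{-2}\|\hat f\|_{H^2}\|\hat g\|_{H^2},
\end{align*}
and hence the second.
\end{proof}

\subsection{The linearized flow in an oscillating field}
We call an operator $\Lambda$ \emph{localized} if
\begin{align*}
|\Lambda|:=\|\jy^3\Lambda\|_{\E\to\E^1}+\|\Lambda\jy^3\|_{\E^{-1}\to\E}<\infty .
\end{align*}
Examples are $\A-\A_0$ and $gJ$ with $g\in\mathcal S$. Fix smooth functions $\nu_\pm(y)$ whose derivatives have compact support, and consider
\begin{align}\label{lin}
\partial_t\bu=\A\bu+\beta(t)\partial_y\bu+\e\sum_\pm e^{\mp i\omega t}\Big(\nu_\pm(y)g_\pm(t,y)e^{\pm iky}J+\Lambda_\pm(t)\Big)\bu+\bff .
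\end{align}
We assume that $\beta$ is real and continuous, that $g_\pm$ and $\Lambda_\pm$ are $C^1$ in $t$, and that
\begin{align}\label{coeff}
\|g_\pm\|_{L^\infty}+|\Lambda_\pm|\le C_0,\qquad |\beta|+\|(\partial_tg_\pm,\partial_yg_\pm)\|_{W^{3,\infty}}+|\partial_t\Lambda_\pm|\le C_0\e^2 .
\end{align}

\begin{proposition}\label{prop_lin}
Let $\omega$ be as in Theorem \ref{thm1} and let $C_0,T>0$. There is $C>0$ such that, for small $\e$ and $t_*\le T\e^{-2}$, every solution $\bu\in C([0,t_*];\E)\cap C^1([0,t_*];\E^{-1})$ of (\ref{lin}) satisfies
\begin{align*}
\sup_{0\le t\le t_*}\|\bu(t)\|\le C\Big(\|\bu(0)\|+\int_0^{t_*}\|\bff\|\,dt\Big).
\end{align*}
\end{proposition}
\begin{proof}
We first remove two parts of the $O(\e)$ term. We treat the upper sign and write $\ad\B=-i\omega\B+\B\A-\A\B$. For the lower sign, replace $(\omega,k)$ by $(-\omega,-k)$.

\medskip\noindent\textbf{Normal form at infinity.}
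We solve the matrix equation
\begin{align}\label{homol}
-i\omega\,m(\kappa)+m(\kappa)\A_0(\kappa)-\A_0(\kappa+k)m(\kappa)=J,
\end{align}
where $\A_0(\kappa)$ is the symbol of $\A_0$. The variables $u_2\pm i\Omega u_1$ diagonalize $\A_0$ and identify $\E^s$ with $H^s\times H^s$. In these variables the entries of $J$ are $\pm(2i\Omega(\kappa))^{-1}$, and (\ref{homol}) requires us to divide them by $i(-\omega\pm\Omega(\kappa)\pm\Omega(\kappa+k))$. These four functions have no zeros by Lemma \ref{lemma_res}. As $|\kappa|\to\infty$, their moduli tend to $\omega\pm k$ or to $\infty$. So the entries of $m$ are symbols of order $-1$, and $m(D)$ maps $\E^s$ to $\E^{s+1}$, also with polynomial weights.

For $\B_1=\nu_+g_+e^{iky}m(D)$ we obtain
\begin{align*}
\ad\B_1=\nu_+g_+e^{iky}J+[\B_1,\A-\A_0]-[\A_0,\nu_+g_+]e^{iky}m(D).
\end{align*}
The first commutator is localized. For the second we use $[\A_0,g]\bu=(0,2g_y\partial_yu_1+g_{yy}u_1)$. The terms in which a derivative falls on $\nu_+$ give a localized operator, and the others are $O(\e^2)$ on $\E$. Hence
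\begin{align*}
\nu_+g_+e^{iky}J+\Lambda_+-\ad\B_1=\tilde\Lambda_++O_{\E\to\E}(\e^2),\qquad |\tilde\Lambda_+|+\e^{-2}|\partial_t\tilde\Lambda_+|\lesssim1 .
\end{align*}

\medskip\noindent\textbf{Normal form near $\Sigma$.}
For fixed $t$, the bounded operator function $\mathcal Y(t')=e^{t'\A}P_s\tilde\Lambda_+P_se^{-t'\A}$ has Fourier transform supported in $\Gamma$. By (\ref{gap}) there is $\varpi\in\mathcal S$ such that the Fourier transform of $\varpi'-i\omega\varpi$ equals $1$ near $\Gamma$. Then $\B_2=\int\varpi\mathcal Y\,dt'$ maps $\E^{-1}$ to $\E^1$ and
\begin{align*}
\ad\B_2=\int(\varpi'-i\omega\varpi)\mathcal Y\,dt'=P_s\tilde\Lambda_+P_s .
\end{align*}

Set $\B_+=\B_1+\B_2$, define $\B_-$ and $\tilde\Lambda_-$ likewise, and put
\begin{align*}
\bw=\bu-\e\sum_\pm e^{\mp i\omega t}\B_\pm\bu,\qquad \Lambda=\sum_\pm e^{\mp i\omega t}\tilde\Lambda_\pm .
\end{align*}
On $\E$, the operators $\B_\pm$ and $[\partial_y,\B_\pm]$ are $O(1)$, and $\partial_t\B_\pm$ is $O(\e^2)$. In particular $\|\bw-\bu\|\lesssim\e\|\bu\|$. Since $\Lambda-P_s\Lambda P_s=\Lambda P_r+P_r\Lambda P_s$, we arrive at
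\begin{align}\label{eqw}
\partial_t\bw=\A\bw+\beta\partial_y\bw+\e\Lambda P_r\bw+\e P_r\Lambda P_s\bw+\mathbf h,\qquad \|\mathbf h\|\lesssim\e^2\|\bw\|+\|\bff\| .
\end{align}

\medskip\noindent\textbf{Energy and smoothing bounds.}
Let $I=[t_0,t_1]\subset[0,t_*]$ have length at most $\delta_1\e^{-2}$, where $\delta_1\le1$. Set $n(t)=\|\jy^{-3}P_r\bw(t)\|_{\E^{-1}}$ and
\begin{align*}
N_0=\|\bw(t_0)\|+\int_I\|\bff\|\,dt,\qquad N_1=\sup_I\|\bw\|,\qquad N_2=\|n\|_{L^2(I)} .
\end{align*}
Take the $\E$-product of (\ref{eqw}) with $\bw$, which is justified by mollification in $y$. Integration by parts gives $|\Re\langle\partial_y\bw,\bw\rangle_\E|\lesssim\|\bw\|^2$. As $\Lambda$ is localized,
\begin{align*}
\|\Lambda P_r\bw\|\lesssim n,\qquad |\langle\Lambda P_s\bw,P_r\bw\rangle_\E|\lesssim\|\jy^3\Lambda P_s\bw\|_{\E^1}\,n\lesssim\|\bw\|\,n .
\end{align*}
Since $\e\int_In\,dt\le\delta_1^{1/2}N_2$, it follows that $N_1\lesssim N_0+\delta_1N_1+\delta_1^{1/2}N_2$.

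Next, apply $\jy^{-3}P_r$ to Duhamel's formula for (\ref{eqw}) in $\E^{-1}$. For the initial value and the sources $\beta\partial_y\bw$, $\e\Lambda P_r\bw$ and $\mathbf h$, we use the first bound of Lemma \ref{lemma_decay} and Minkowski's inequality. For the source $\e P_r\Lambda P_s\bw$, we use the second bound and Young's inequality. This yields
\begin{align*}
N_2\lesssim N_0+\delta_1N_1+\delta_1^{1/2}N_2+\e\|\bw\|_{L^2(I;\E)}\lesssim N_0+\delta_1^{1/2}(N_1+N_2).
\end{align*}
For a small $\delta_1$ independent of $\e$ we conclude that $N_1\lesssim N_0$. At most $T/\delta_1+1$ such intervals cover $[0,t_*]$.
\end{proof}

\section{The approximate solution}\label{section_background}
By finite speed of propagation, it suffices to prove Theorem \ref{thm1} for compactly supported $A_0$, which we assume in \S\ref{section_background} and \S\ref{section_nonlinear}. The function
\begin{align}\label{A}
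A(\tau,\xi)=A_0(\xi-c\tau)\exp\big(12i\omega^{-1}\tau|A_0(\xi-c\tau)|^2\big)
\end{align}
solves $\omega A_\tau+kA_\xi=12i|A|^2A$. We put $\alpha(\tau)=A(\tau,0)$ and normalize the scattering state as
\begin{align*}
\eta=\frac{e_k}{2-k^2+3ik}=(\chi_-+\mathsf t\chi_+)e^{iky}+\eta_0,\qquad |\mathsf t|=1,\quad \eta_0\in\mathcal S .
\end{align*}

\subsection{Profiles}
With $X$ from (\ref{law}) and a constant phase $\theta_0$, we use the variables
\begin{align}\label{variables}
\tau=\e^2t\in[-\rho,T+1],\qquad y=x-X(\tau),\qquad \xi=\e^2y,\qquad \theta=\omega t-kX(\tau)+\theta_0 .
\end{align}
Note that $X=0$ for $|\tau|\le\rho$. Writing $Z_0=\partial_y+k\partial_\theta$, we have
\begin{align}\label{derivs}
\partial_x=\partial_y+\e^2\partial_\xi,\qquad \partial_t=\omega\partial_\theta+\e^2(\partial_\tau-X'Z_0)-\e^4X'\partial_\xi .
\end{align}
A \emph{profile} is a real-valued expression
\begin{align*}
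\chi_-V^-+\chi_+V^++\sum_ng_n(\tau,y)e^{-in\theta},\qquad V^\pm=\sum_{(n,\kappa)}a^\pm_{n,\kappa}(\tau,\xi)e^{i(\kappa y-n\theta)},
\end{align*}
with finite sums over $n\in\mathbb Z$ and over \emph{modes} $(n,\kappa)\in\mathbb Z\times\R$. The $g_n$ are smooth in $\tau$ with values in $\mathcal S$ and vanish for $|\tau|\le\rho$. The amplitudes $a^\pm_{n,\kappa}$ are smooth and compactly supported on $[-\rho,T+1]\times\{\pm\xi\ge0\}$ and vanish for $|\tau|+|\xi|\le\rho$. We call $V^\pm$ the \emph{far fields}. Profiles do not depend on $\e$ or $\theta_0$. Through (\ref{variables}) they become functions of $(t,x)$ that are $O(1)$ in every $W^{s,\infty}$ and $O(\e^{-1})$ in every $H^s$.

Products and derivatives of profiles, and their products with $K$, contain terms $g(\tau,y)a(\tau,\xi)$ with $g$ Schwartz in $y$. In such terms we replace $a$ by its Taylor expansion in $\xi=\e^2y$. For
\begin{align*}
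U=K(y)+\sum_{j=1}^6\e^jU_j,\qquad \bU=(U,\partial_tU),
\end{align*}
with profiles $U_j$, this gives profiles $R_j$ such that
\begin{align}\label{expansion}
\mathcal N(U)=\sum_{j=1}^6\e^jR_j+O_{L^2}(\e^6).
\end{align}
Here $R_j$ is the sum of $(\omega^2\partial_\theta^2+L)U_j$, with $\xi=0$ in its Schwartz part, and terms determined by $U_1,\dots,U_{j-1}$.

\begin{proposition}\label{prop_app}
There exist profiles $U_1,\dots,U_6$, with
\begin{align}\label{U1}
U_1=2\Re\Big[\big((\chi_-+\mathsf t\chi_+)A(\tau,\xi)e^{iky}+\alpha(\tau)\eta_0(y)\big)e^{-i\theta}\Big],
\end{align}
such that
\begin{align}\label{app_bounds}
\|Z\bU-(K'(y),0)\|_{\E}\lesssim\e,\qquad \|\mathcal N(U)\|_{L^2}\lesssim\e^6 .
\end{align}
For $\theta_0=0$, the difference $\bU(0)-(K+\psi_\e(0),\partial_t\psi_\e(0))$ is $O(\e^3)$ in $\E$ and vanishes for $|x|\le\rho\e^{-2}$.
\end{proposition}

The first bound in (\ref{app_bounds}) holds for any choice of $U_2,\dots,U_6$. Indeed, $Z-Z_0$ carries a factor $\e^2$ by (\ref{derivs}), and $Z_0$ annihilates the far fields of $U_1$. The next two subsections prove the rest.

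\subsection{Construction of the profiles}
We construct the $U_j$ so that
\begin{align}\label{Rj}
R_j=f_j(\tau)K'(y),\qquad 1\le j\le6 .
\end{align}

\medskip\noindent\textbf{Equations for the far fields.}
Fix a side $\pm$ and write $V_j$ for the far field of $U_j$. Since $W'(\pm1+V)=4V\pm6V^2+2V^3$, the far field of $R_j$ vanishes if
\begin{align}\label{far}
\mathcal L_0V_j+\mathcal TV_{j-2}\pm6\sum_{l+m=j}V_lV_m+2\sum_{l+m+m'=j}V_lV_mV_{m'}+\mathcal R_j=0 .
\end{align}
Here $\mathcal L_0=\omega^2\partial_\theta^2+L_0$, the term $\mathcal R_j$ is linear in $V_1,\dots,V_{j-4}$, and $\mathcal T=2\omega\partial_\theta(\partial_\tau-X'Z_0)-2\partial_y\partial_\xi$.

The operator $\mathcal L_0$ multiplies the mode $(n,\kappa)$ by $\kappa^2+4-n^2\omega^2$. Call the mode \emph{resonant} if this number is zero, that is, if $(n\omega,\kappa)\in\mathcal H$. Let $\Pi$ be the projection onto the resonant modes. On a resonant amplitude, $\mathcal T$ acts as
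\begin{align*}
-2in\omega\Big(\partial_\tau+\frac{\kappa}{n\omega}\partial_\xi-iX'(\kappa-nk)\Big).
\end{align*}
The nonresonant part of (\ref{far}) expresses $(1-\Pi)V_j$ through $V_1,\dots,V_{j-1}$, and we always define $(1-\Pi)V_j$ in this way. By Lemma \ref{lemma_res}, $\Pi(\Pi V\cdot\Pi V')=0$. So the resonant part of (\ref{far}) holds at orders $1$ and $2$, and at order $j+2$ it does not involve $\Pi V_{j+1}$. We regard it as an equation for $\Pi V_j$.

Take $U_1$ from (\ref{U1}). Then $V_1=2\Re z$, where $z=Ae^{i(ky-\theta)}$ on the left and $z=\mathsf tAe^{i(ky-\theta)}$ on the right. We find
\begin{align*}
V_2^{\flat}:=(1-\Pi)V_2=\pm\big(\Re z^2-3|z|^2\big).
\end{align*}
The resonant equation at order $3$ reads $-2i(\omega A_\tau+kA_\xi)-24|A|^2A=0$, and holds by (\ref{A}). At $\xi=0$ we have $U_1=2\Re(\alpha\eta e^{-i\theta})$, so $R_1=0$.

For $j\ge2$, the resonant equation at order $j+2$ is linear in $w=\Pi V_j$:
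\begin{align}\label{transport}
\mathcal Tw+\Pi\Big[-144\,V_1\mathcal L_0^{-1}(V_1w)+\big(6V_1^2\pm12V_2^{\flat}\big)w\Big]=\mathcal F_j,
\end{align}
where $\mathcal F_j$ is determined by $V_1,\dots,V_{j-1}$. The bracket shifts modes by $0$ or $\pm(2,2k)$, and its unshifted part multiplies each amplitude by a real multiple of $|A|^2$. By Lemma \ref{lemma_res}, the only resonant modes linked by a nonzero shift are the conjugate modes $\pm(1,k)$. Thus (\ref{transport}) splits into scalar equations
\begin{align*}
\partial_\tau a+\frac\kappa{n\omega}\partial_\xi a=p_1a+p_2\bar a+p_3,\qquad n\ge1,\quad \kappa\in\{k_n,-k_n\},
\end{align*}
with smooth known coefficients. Call a mode \emph{outgoing} if its speed points away from $\xi=0$, and \emph{incoming} otherwise. Integration along characteristics determines an incoming amplitude from its values at $\tau=0$. An outgoing amplitude also requires its values at $\xi=0$. For $\tau\le0$ all values at $\xi=0$ are taken to be zero. All speeds have modulus in $(0,1)$. Hence, if data and sources vanish for $|\tau|+|\xi|\le\rho$, then so does the solution, and it is smooth and compactly supported.

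We prescribe zero values at $\tau=0$, with one exception. On the left we take
\begin{align}\label{V3}
\Pi V_3|_{\tau=0}=-2\omega^{-1}\sin\theta\;\Re\big(A_\tau(0,\xi)e^{iky}\big).
\end{align}

\medskip\noindent\textbf{Induction.}
Let $j\ge2$ and suppose $U_1,\dots,U_{j-1}$ are constructed. Solve (\ref{transport}) for the incoming amplitudes. Let $U_j^\sharp$ be the profile made of these and of $(1-\Pi)V_j^\pm$, without Schwartz part. For the choice $U_j=U_j^\sharp$ the far fields of $R_j$ vanish, so $R_j=-\sum_nh_n(\tau,y)e^{-in\theta}$ with finitely many Schwartz functions $h_n$.

For $n\ge1$, take the outgoing solution (\ref{outgoing}) of $(L-n^2\omega^2)u=h_n$. Use $\beta_\pm(\tau)$ as the values at $\xi=0$ of the outgoing amplitudes, and $g$ as the Schwartz part $g_n$. Negative $n$ follow by conjugation. For $n=0$, solve $Lg_0=h_0+f_jK'$. Adding these terms to $U_j^\sharp$ gives a profile $U_j$ that satisfies (\ref{transport}) and (\ref{Rj}).

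By induction, $U_j$ and $R_j$ contain only harmonics $n\equiv j \pmod 2$. In particular, $f_1=f_3=f_5=0$.

\medskip\noindent\textbf{Initial values.}
At $\tau=0$ all Schwartz parts vanish, as do $V_1^+,V_2^+,V_3^+$. On the left, $\Pi V_2=0$ and $(1-\Pi)V_3=\frac12\Re z^3$. Let $\theta_0=0$. The term (\ref{V3}) vanishes at $t=0$, and its contribution to $\partial_tU$ cancels $\e^3\partial_\tau V_1$. Therefore $\bU(0)$ agrees with $(K+\psi_\e(0),\partial_t\psi_\e(0))$ up to far fields of order $\e^4$. This proves the last assertion of Proposition \ref{prop_app}.

\subsection{The force balance}
In view of (\ref{expansion}) and (\ref{Rj}), it remains to show that $f_2=f_4=0$.

\medskip\noindent\textbf{The second harmonic.}
The source $\mathcal F_2$ is the resonant part of a sum of modes $(l,lk)$ with $l$ even, so it vanishes. Hence
\begin{align*}
\Pi V_2^\pm=2\Re\big(B^\pm(\tau,\xi)e^{i(\pm k_2y-2\theta)}\big),
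\end{align*}
and (\ref{transport}) shows that $|B^\pm|^2$ is transported with speed $\pm k_2/2\omega$. The harmonic $n=2$ of $U_2|_{\xi=0}$ is $\alpha^2u$, where
\begin{align}\label{second}
(L-4\omega^2)u=-6K\eta^2,\qquad u=b_\pm e^{\pm ik_2y}+d_\pm e^{2iky}+o(1)\quad\text{as }y\to\pm\infty,
\end{align}
with constants $b_\pm,d_\pm$. Thus $B^\pm(\tau,0)=b_\pm\alpha^2$ and
\begin{align}\label{Bmass}
\int_{\pm\xi>0}|B^\pm|^2\,d\xi=\frac{k_2}{2\omega}|b_\pm|^2\int_0^\tau|\alpha|^4\,d\tau' .
\end{align}
In Appendix \ref{appendix} we verify, in agreement with \cite[(46)]{FLR}, that
\begin{align}\label{bpm}
|b_\pm|=\frac{6\pi\omega^3}{k_2(\omega^2-3)\sqrt{4\omega^2-3}\,\sinh\pi\omega_\mp}.
\end{align}
Comparison with (\ref{FG}) gives
\begin{align}\label{Fb}
F=2k_2\big((k_2-2k)|b_+|^2-(k_2+2k)|b_-|^2\big).
\end{align}

\medskip\noindent\textbf{Expansion of $Q$.}
Let a bar denote the average over $\theta_0\in[0,2\pi]$ when applied to $Q$, $q_j$ or $U_2$. The density (\ref{Q}) of $U$ has an expansion $c(K')^2+\sum_{j=1}^4\e^jq_j+O_{L^1}(\e^3)$ with profiles $q_j$. By parity, $\bar q_1=\bar q_3=0$.

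In a far field, the leading quadratic part of $q$ is
\begin{align*}
\omega V_\theta V_y+\tfrac c2\big(\omega^2V_\theta^2+V_y^2+4V^2\big).
\end{align*}
Its mean in $(y,\theta)$ is diagonal in the modes. For $V=2\Re(ae^{i(\kappa y-n\theta)})$ with $(n,\kappa)$ resonant, it equals
\begin{align}\label{symbol}
-2n\omega(\kappa-nk)|a|^2 .
\end{align}
This is zero for the mode $(1,k)$. Hence $\bar q_2$ has no far field and can be computed at $\xi=0$. Using $\Im(\bar\eta\eta')=k$ and $|\eta'|^2+W''(K)|\eta|^2=\omega^2|\eta|^2+\frac12(|\eta|^2)''$, we find
\begin{align*}
\bar q_2=-X'(K')^2-2\omega k|\alpha|^2(1-|\eta|^2)+\partial_y\Big(\tfrac c2|\alpha|^2(|\eta|^2)'+cK'\bar U_2\Big).
\end{align*}
Moreover, $n_k^2(1-|\eta|^2)=3\omega^2\sech^2y-9\sech^4y$ and $n_k^2=\omega^2(\omega^2-3)$. Consequently
\begin{align}\label{q2}
\int\bar q_2\,dy=-MX'-G|\alpha|^2 .
\end{align}

Let $m^\pm(\tau,\xi)$ be the amplitudes of the mode $(0,0)$ in $q_4$. The other terms of $\bar q_4$ are Schwartz or oscillate in $y$, so
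\begin{align*}
\int\bar q_4\,dy=\e^{-2}\sum_\pm\int_{\pm\xi>0}m^\pm\,d\xi+O(1).
\end{align*}
We list the contributions to $m^\pm$. The product of $V_1$ and $V_3$ contributes nothing, by (\ref{symbol}). The square of $\Pi V_2$ contributes $-4\omega(\pm k_2-2k)|B^\pm|^2$. The square of $V_2^\flat$ and the terms $\pm V_1^2V_2$ and $V_1^4$ give multiples of $|A|^4$. Since $Z_0V_1=0$, the slow derivatives of $V_1$ give only multiples of $\Im(\bar AA_\xi)$ and $\Im(\bar AA_\tau)$. After eliminating $A_\tau$,
\begin{align*}
m^\pm=-4\omega(\pm k_2-2k)|B^\pm|^2+c_1|A|^4+c_2\Im(\bar AA_\xi).
\end{align*}
The constants $c_1,c_2$ are the same on both sides, because $W$ is even and $|\mathsf t|=1$. By (\ref{A}), the integrals of $|A|^4$ and $\Im(\bar AA_\xi)$ over $\R$ do not depend on $\tau$. Combining (\ref{Bmass}), (\ref{Fb}) and (\ref{q2}), we obtain
\begin{align}\label{Qbar}
\bar Q(t)-\bar Q(0)=-\e^2\Big(MX'+G|\alpha|^2+F\int_0^\tau|\alpha|^4\,d\tau'\Big)+O(\e^3)=O(\e^3).
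\end{align}
The last step is (\ref{law}), since $|\alpha(\tau)|=|A_0(-c\tau)|$.

On the other hand, (\ref{dQ}), (\ref{expansion}), (\ref{Rj}) and the first bound in (\ref{app_bounds}) give, uniformly in $\theta_0$,
\begin{align*}
Q(t)-Q(0)=\int_0^\tau(M+O(\e))(f_2+\e^2f_4)\,d\tau'+O(\e^4).
\end{align*}
Compare this with (\ref{Qbar}) as $\e\to0$ with $\tau$ fixed. We get first $f_2=0$ and then $f_4=0$. This completes the proof of Proposition \ref{prop_app}. \qed

\section{Nonlinear analysis}\label{section_nonlinear}
We now prove Theorem \ref{thm1}. Take $\theta_0=0$ and $\delta\le1$, and write $\boldsymbol\phi=(\phi,\phi_t)$ and $E=E_0+\e^3$. By Proposition \ref{prop_app},
\begin{align}\label{init}
\|\boldsymbol\phi(0)-\bU(0)\|\lesssim E,\qquad |\langle\phi_t(0)-U_t(0),K'\rangle|\lesssim\e E .
\end{align}

\subsection{The modulated perturbation}
For $|\sigma|\le1$ we translate the approximate solution along $Z$:
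\begin{align*}
\bU^\sigma(t,x)=\bU(t+c\sigma,x+\sigma),\qquad z=X\big(\e^2(t+c\sigma)\big)-\sigma .
\end{align*}
In $\bU^\sigma$, the variables (\ref{variables}) take the values $y=x-z$ and $\theta=\omega t-kz$. We set
\begin{align*}
\bv(t,y)=(\boldsymbol\phi-\bU^\sigma)(t,y+z)
\end{align*}
and choose $\sigma=\sigma(t)$ so that
\begin{align}\label{orth}
\langle v_1,K'\rangle=0 .
\end{align}
The left-hand side equals $\int(\phi-U^\sigma)K'(x-z)\,dx$. It is $C^1$ in $(t,\sigma)$, and its $\sigma$-derivative is $-M+O(\e+\|\bv\|)$ by (\ref{app_bounds}). Thus (\ref{init}) gives a solution at $t=0$ with $|\sigma(0)|+\|\bv(0)\|\lesssim E$. By the implicit function theorem it continues as a $C^1$ function while
\begin{align}\label{boot}
\|\bv(t)\|\le\e^2,\qquad |\sigma(t)|\le\tfrac12 .
\end{align}
Let $[0,t_*]\subset[0,T\e^{-2}]$ be the maximal interval on which this holds. For small $\delta$ and $\e$ we have $t_*>0$. On this interval, with $U$ evaluated at the translated point,
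\begin{align}\label{eqv}
\partial_t\bv=\dot z\,\partial_y\bv+\begin{pmatrix}v_2\\ \partial_y^2v_1-W'(U+v_1)+W'(U)-\mathcal N(U)\end{pmatrix}-\dot\sigma Z\bU .
\end{align}

\subsection{Closing the estimates}
\noindent\textbf{Bound on $\dot\sigma$.}
For $\|\bv\|\le\e$, integration by parts and (\ref{app_bounds}) give
\begin{align}\label{Qlin}
\begin{split}
Q(\bU+\bv)-Q(\bU)&=\int\big(v_2ZU-v_1ZU_t+c\,v_1\mathcal N(U)\big)dy+O(\|\bv\|^2)\\
&=\langle v_2,K'\rangle+O(\e\|\bv\|).
\end{split}
\end{align}
Together with (\ref{init}), this shows $|Q(\boldsymbol\phi(0))-Q(\bU(0))|\lesssim\e E$. The quantity $Q(\boldsymbol\phi)$ is conserved. By (\ref{dQ}) and (\ref{app_bounds}), $Q(\bU)$ varies by $O(\e^4)=O(\e E)$ over the whole time interval. Applying (\ref{Qlin}) at time $t$, we conclude that
\begin{align}\label{v2}
|\langle v_2,K'\rangle|\lesssim\e(E+\|\bv\|).
\end{align}
Differentiation of (\ref{orth}) gives
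\begin{align*}
\dot\sigma\langle ZU,K'\rangle=\langle v_2,K'\rangle+\dot z\langle\partial_yv_1,K'\rangle,\qquad \dot z=\e^2X'(1+c\dot\sigma)-\dot\sigma .
\end{align*}
Therefore
\begin{align}\label{sigma}
|\dot\sigma|\lesssim\e(E+\|\bv\|),\qquad |\dot z|\lesssim\e^2 .
\end{align}

\medskip\noindent\textbf{Bound on $\bv$.}
Let $\bu=(1-P_0)\bv$, with $P_0$ acting on each component. By (\ref{orth}) and (\ref{v2}), $u_1=v_1$ and $\|\bv\|\lesssim\|\bu\|+\e E$. By (\ref{boot}),
\begin{align*}
W'(U+v_1)-W'(U)=\big(W''(K)+12\e KU_1\big)v_1+O(\e^2|v_1|).
\end{align*}
Apply $1-P_0$ to (\ref{eqv}). This removes the leading part $(K',0)$ of $Z\bU$, so the last term is $O(\e|\dot\sigma|)$ in $\E$. Also, $(1-P_0)\partial_y\bv-\partial_y\bu=O(\|\bv\|)$ in $\E$. With (\ref{app_bounds}) and (\ref{sigma}) we get
\begin{align*}
\partial_t\bu=\A\bu+\dot z\,\partial_y\bu+12\e(1-P_0)KU_1J\bu+\bff,\qquad \|\bff\|\lesssim\e^2(E+\|\bu\|).
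\end{align*}
By (\ref{U1}), this equation has the form (\ref{lin}) with
\begin{align*}
\beta=\dot z,\qquad \nu_+=\mathsf t\chi_+-\chi_-,\qquad g_+=12e^{ikz(t)}A\big(\e^2(t+c\sigma(t)),\e^2y\big),
\end{align*}
and $\nu_-=\bar\nu_+$, $g_-=\bar g_+$. The remaining terms contain $P_0$ or a rapidly decaying coefficient and make up the localized operators $\Lambda_\pm$. The bounds (\ref{coeff}) follow from (\ref{sigma}). Proposition \ref{prop_lin} on $[0,t]$ yields
\begin{align*}
\|\bu(t)\|\lesssim E+\e^2\int_0^t\|\bu(t')\|\,dt',\qquad 0\le t\le t_* .
\end{align*}

\medskip\noindent\textbf{Conclusion.}
Gronwall's inequality and (\ref{sigma}) give
\begin{align*}
\|\bv(t)\|\lesssim E\le(\delta+\e)\e^2,\qquad |\sigma(t)|\lesssim\e^{-1}E\lesssim\e,
\end{align*}
with constants independent of $\delta$. For small $\delta$ and $\e$ the inequalities (\ref{boot}) are strict, so $t_*=T\e^{-2}$. Finally, $\|U^\sigma-K(\cdot-z)\|_{L^\infty}\lesssim\e$ and $|z-X(\e^2t)|\lesssim\e$. Theorem \ref{thm1} follows. \qed

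\section{The high-frequency regime}\label{section_high}
In this section we prove Theorem \ref{thm2}.

\subsection{The averaged equation}
Let $m_j$ be the mean of $\psi^j$ over a period. From (\ref{stokes}),
\begin{align*}
m_1=0,\qquad m_2=2\e^2+O(\e^4),\qquad m_3=-3\e^4+O(\e^6).
\end{align*}
The mean of $W'(u+\psi)$ is the cubic
\begin{align*}
P(u)=2u^3-2(1-3m_2)u+2m_3 .
\end{align*}
Averaging the equation for $\Psi_\e$ shows that $\mu_-=-1+O(\e^2)$ is a root of $P$. The other roots are $\mu_+=1+O(\e^2)$ and $\mu_0=-3\e^4+O(\e^6)$, and the three add up to zero. Set
\begin{align*}
\lambda=\tfrac12(\mu_+-\mu_-)=1+O(\e^2),\qquad \mathfrak a=-3\mu_0,\qquad R=\lambda/\mathfrak a .
\end{align*}
Then $\phi_*(t,x)=-\frac12\mu_0-\lambda u(\lambda t,R-\lambda x)$ solves $(\partial_t^2-\partial_x^2)\phi_*+P(\phi_*)=0$ if and only if $u(t,s)$ solves
\begin{align}\label{tilt}
u_{tt}-u_{ss}+W'(u)+R^{-1}(1-u^2)=0 .
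\end{align}
Fix an even cut-off $\chi\in C_c^\infty(-\frac12,\frac12)$ that equals $1$ on $[-\frac14,\frac14]$. Let $K_R=\chi(\cdot/R)K+(1-\chi(\cdot/R))\operatorname{sign}$. We take $u(0,s)=K_R(s-R)$ and $u_t(0,s)=0$, and define $K_\e=\phi_*(0)$. This function has the properties stated in the theorem.

The next lemma is a simple case of semilinear geometric optics, cf.\ \cite{JR}.

\begin{lemma}\label{lemma_av}
Fix $\e$ and $T$, and put $\varsigma=\sqrt{1+p^2}\,t-px$. Then $w=\phi-\phi_*-\psi(\varsigma)$ tends to zero as $p\to\infty$, uniformly on $[0,T\e^{-4}]\times\R$.
\end{lemma}
\begin{proof}
The function $w$ has zero initial data and solves
\begin{align*}
w_{tt}-w_{xx}=W'(\phi_*+\psi)-W'(\phi_*+\psi+w)-h(\phi_*,\varsigma),
\end{align*}
where $h(u,\varsigma)=W'(u+\psi(\varsigma))-P(u)+\psi''(\varsigma)$ is periodic in $\varsigma$ with mean zero. The functions $\phi_*$ and $\partial_x\phi_*$ are bounded on the strip and do not depend on $p$. Integration by parts in $x$ shows that the integral of $h(\phi_*,\varsigma)$ over any backward light cone in the strip is at most $C_{\e,T}/p$ in modulus. While $|w|\le1$, d'Alembert's formula and Gronwall's inequality give $|w|\le C'_{\e,T}/p$. For large $p$ this bound therefore holds on the whole strip.
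\end{proof}

\subsection{Motion in the tilted potential}
Galv\~ao-Sousa and Jerrard \cite{GJ} proved that fronts of (\ref{tilt}) move along hyperbolas. We need a pointwise form of their result, which we prove by a variant of their argument.

\begin{lemma}\label{lemma_tilt}
Fix $T'>0$. For large $R$ and $0\le t\le T'R$, put $\gamma=\sqrt{1+t^2/R^2}$. There is $s_t=R\gamma+O(1)$ such that $\|u(t)-K(\gamma(\cdot-s_t))\|_{L^\infty}\lesssim R^{-1/2}$.
\end{lemma}
\begin{proof}
Use coordinates $t=r\sinh\vartheta$, $s=r\cosh\vartheta$ with $0\le\sinh\vartheta\le8T'$. By finite speed of propagation, $u=-1$ for $r\le\frac12Re^{-\vartheta}$ and $u=1$ for $r\ge\frac32Re^{\vartheta}$. So $r$ is comparable to $R$ in all the $r$-integrals below. With $b=u_r-(1-u^2)$, equation (\ref{tilt}) becomes
\begin{align*}
r^{-2}u_{\vartheta\vartheta}=b_r-2ub+r^{-1}b+(r^{-1}-R^{-1})(1-u^2).
\end{align*}
Define
\begin{align*}
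I_1=\frac R2\int\big(r^{-2}u_\vartheta^2+b^2\big)r\,dr,\quad I_2=\int(r-R)^2(1-u^2)u_r\,dr,\quad I_3=\int(r-R)^2(1-u^2)^2dr .
\end{align*}
Integration by parts gives
\begin{align*}
I_1'=\tfrac12I_2'=-\int(r-R)(1-u^2)u_\vartheta\,dr .
\end{align*}
Initially $I_1,I_2=O(1)$, so $I_2=2I_1+O(1)$. From $(1-u^2)^2\le2(1-u^2)u_r+b^2$ we infer $I_3\lesssim1+I_1$. Hence $I_1'\lesssim(I_3I_1)^{1/2}\lesssim1+I_1$, and
\begin{align}\label{rindler}
\|u_\vartheta\|_{L^2(dr)}+R\|b\|_{L^2(dr)}+I_3\lesssim1 .
\end{align}

Let $r_*(\vartheta)$ be a zero of $u(\vartheta,\cdot)$. The difference $h=u-K(r-r_*)$ satisfies
\begin{align*}
h(r)=\int_{r_*}^r\frac{\cosh^2(r'-r_*)}{\cosh^2(r-r_*)}\,(b-h^2)(r')\,dr' .
\end{align*}
A continuity argument in $r$ gives $|h|\lesssim R^{-1}$. Now (\ref{rindler}) implies
\begin{align}\label{zero}
|r_*(\vartheta)-R|\lesssim1,\qquad |r_*(\vartheta)-r_*(\vartheta')|\lesssim|\vartheta-\vartheta'|+R^{-1}.
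\end{align}

These coordinates cover the part of the strip $0\le t\le T'R$ to the right of the hyperbola $r=R/8$. For the rest, take a cut-off $\tilde\chi(t,s)$ with gradient $O(R^{-1})$ that equals $1$ to the left of $r=R/8$ and $0$ to the right of $r=R/4$. The density $e=\frac12(u_t^2+u_s^2+(1-u^2)^2)$ obeys $|\partial_te-\partial_s(u_tu_s)|\le e/R$. By (\ref{rindler}), its space-time integral between the two hyperbolas is $O(R^{-1})$. Since $\tilde\chi e=0$ at $t=0$, Gronwall's inequality gives $\int\tilde\chi e\,ds\lesssim R^{-2}$. As $|\partial_s(u-u^3/3)|\le e$ and $u=-1$ far to the left, we get $|u+1|\lesssim R^{-1}$ to the left of $r=R/8$.

Finally, fix $t$, let $\sinh\vartheta_t=t/R$ and put $s_t=R\gamma+(r_*(\vartheta_t)-R)/\gamma$. If $|s-R\gamma|\le R^{1/4}$, then
\begin{align*}
r=R+\gamma(s-R\gamma)+O(R^{-1/2}),\qquad \vartheta=\vartheta_t+O(R^{-3/4}),
\end{align*}
and the claim follows from (\ref{zero}) and the bound on $h$. Otherwise, both $u$ and $K(\gamma(s-s_t))$ equal $\operatorname{sign}(s-R\gamma)+O(R^{-1})$.
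\end{proof}

Apply Lemma \ref{lemma_tilt} with $T'=10T$ and put $Y(t)=(R-s_{\lambda t})/\lambda$. Since $R^{-1/2}\lesssim\e^2$ and $\lambda=1+O(\e^2)$, we obtain
\begin{align*}
\phi_*(t,x)=K\big(\gamma(t)(x-Y(t))\big)+O(\e^2),\qquad Y(t)=-\frac{\gamma(t)-1}{\mathfrak a}+O(1),
\end{align*}
with $\gamma(t)$ as in Theorem \ref{thm2}. The theorem follows from Lemma \ref{lemma_av} and $|\psi|\lesssim\e$. \qed

\section{Discussion}\label{section_discussion}
\subsection{The exceptional frequencies}
The three frequencies omitted in Theorem \ref{thm1} enter only through (\ref{gap}), and Proposition \ref{prop_app} holds for all $\omega>2$. At $\omega=2\sqrt3$ the wave is in parametric resonance with the internal mode. At $\omega=2+\sqrt3$ it couples the internal mode to the threshold. The law (\ref{law}) may fail at these two values. The exclusion of $\omega=4$ is probably technical, as we make no use of dispersion near the threshold.

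\subsection{Longer times}
At fixed frequency, (\ref{law}) suggests that the speed becomes of order one after a time of order $\e^{-4}$. We do not prove this. Small periodic waves of (\ref{phi4}) are modulationally unstable with growth rate of order $\e^2$, so one should expect a generic wave train to lose its monochromatic form much earlier. Theorem \ref{thm2} avoids this obstacle because time dilation slows the instability down as $p\to\infty$.

\appendix
\section{Derivation of (\ref{bpm})}\label{appendix}
Fix a sign and put $\tilde e=e_{\mp k_2}$ and $\mu=2k\mp k_2$, so that $|\mu|=2\omega_\mp\ne0$. By (\ref{second}),
\begin{align*}
\big[u\tilde e'-u'\tilde e\big]_{-N}^{N}=-\frac{6}{(2-k^2+3ik)^2}\int_{-N}^NKe_k^2\tilde e\,dy .
\end{align*}
As $N\to\infty$, each side is a constant plus multiples of $e^{\pm i\mu N}$ plus $o(1)$. The constant on the left has modulus $2k_2n_{k_2}|b_\pm|$. The integrand on the right is $e^{i\mu y}$ times a polynomial in $\tanh y$. Integrate it around the rectangle with corners $\pm N$ and $\pm N+i\pi$. The vertical sides contribute no constant, and the only pole is at $i\pi/2$. So the constant part of the integral is $i\pi\varrho/\sinh(\pi\mu/2)$, where
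\begin{align*}
\varrho=\operatorname*{Res}_{z=0}\big(\coth z\;E_k(z)^2E_{\mp k_2}(z)\big),\qquad E_\kappa(z)=(3\coth^2z-3i\kappa\coth z-\kappa^2-1)e^{i\kappa z}.
\end{align*}
The equation $E_\kappa''=(6\sinh^{-2}z-\kappa^2)E_\kappa$ gives, with $l=2+\kappa^2$,
\begin{align*}
\tfrac13z^2E_\kappa=1+\tfrac l6z^2+\big(\tfrac{l^2}{24}-\tfrac1{10}\big)z^4+(\ast)z^5+\big(-\tfrac{l^3}{144}+\tfrac l{36}-\tfrac2{189}\big)z^6+O(z^7).
\end{align*}
The coefficients marked $(\ast)$ do not affect the residue. Writing $w=\omega^2$, we have up to $O(z^7)$
\begin{align*}
z\coth z\,\big(\tfrac13z^2E_k\big)^2&=1+\tfrac{w-1}3z^2+\tfrac{w(w-3)}9z^4+(\ast)z^5+\big(\tfrac{w^2}{27}-\tfrac{2w}{15}+\tfrac{31}{945}\big)z^6,\\
\tfrac13z^2E_{\mp k_2}&=1+\tfrac{2w-1}3z^2+\big(\tfrac{2w^2}3-\tfrac{2w}3+\tfrac1{15}\big)z^4+(\ast)z^5-\big(\tfrac{4w^3}9-\tfrac{2w^2}3+\tfrac{2w}9+\tfrac2{189}\big)z^6 .
\end{align*}
The coefficient of $z^6$ in the product is $-\frac4{27}w^3$, so $\varrho=-4\omega^6$. Therefore
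\begin{align*}
2k_2n_{k_2}|b_\pm|=\frac{24\pi\omega^6}{n_k^2\sinh\pi\omega_\mp}.
\end{align*}
Inserting $n_k^2=\omega^2(\omega^2-3)$ and $n_{k_2}=2\omega\sqrt{4\omega^2-3}$ gives (\ref{bpm}).

\end{document}
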